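\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\K}{\mathbf K}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}
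\newcommand{\sfE}{\mathsf E}
\newcommand{\sfM}{\mathsf M}
\newcommand{\hE}{\widehat{\mathsf E}}
\newcommand{\hW}{\widehat{\mathsf W}}
\newcommand{\Fuk}{\mathsf{Fuk}}
\newcommand{\DQ}{\mathsf{DQ}}
\newcommand{\DRH}{\mathsf{DRH}}
\newcommand{\RH}{\mathsf{RH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\mathrm R\mathcal Hom}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\mush}{\mu\mathrm{sh}}
\newcommand{\muhom}{\mu hom}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Cpp}{\C(\!(\hbar)\!)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Deformation quantization and the Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact spin holomorphic Lagrangian in a compact holomorphic symplectic manifold $(S,\Omega)$ supports a simple deformation quantization module. It is also an object of the Fukaya category of the real symplectic form $\Re(e^{-i\theta}\Omega)$. We prove that, for all but countably many $\theta$, the two $A_\infty$-categories spanned by any finite collection of such Lagrangians are quasi-isomorphic. The intersections may be arbitrarily singular. This establishes Kapustin's conjecture for these objects and shows that the local Fukaya category of Gunningham and Safronov computes the Floer-theoretic products of all orders. Combined with a theorem of Mladenov, it gives the formality of the Fukaya category conjectured by Smith.
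\end{abstract}

\maketitle

\section*{Introduction}

Fix a compact holomorphic symplectic manifold $(S,\Omega)$ of complex dimension $2n>0$, together with compact connected holomorphic Lagrangian submanifolds $L_1,\dots,L_r$ which are spin. They are the objects of $A_\infty$-categories of two quite different kinds:
\begin{itemize}
\item The $L_i$ are Lagrangian for each real symplectic form $\omega_\theta=\Re(e^{-i\theta}\Omega)$. Given gradings and spin structures, they span a full subcategory $\Fuk_\theta$ of the Fukaya category of $(S,\omega_\theta)$. It is linear over the Novikov field $\K$, and its operations count pseudoholomorphic polygons.
\item Given square roots $K_{L_i}^{1/2}$, the $L_i$ support simple modules $\sfM_i$ over the canonical deformation quantization $\hW_S$ \cite{PS,DS}. These span a $\Cpp$-linear dg category $\DQ$. Gunningham and Safronov \cite{GS} build from the same objects a $\C$-linear dg category $\DRH$, their local Fukaya category, and identify its morphism spaces with the cohomology of the DT sheaves $\phi_{L_i\cap L_j}$.
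\end{itemize}

Kapustin \cite{Kap} predicted that A-branes for $\omega_\theta$ are modules over a noncommutative deformation of $S$. The prediction reappears in the generalized Riemann--Hilbert correspondence of Kontsevich and Soibelman \cite{KoSo}, and Mladenov \cite[Conjecture 1.5.3]{Mla} has made it precise for Lagrangians that meet cleanly. The relation of $\DRH$ to Floer theory in $S$ is raised in \cite{GS} and left open. We prove the comparison with no condition on the intersections.

\begin{maintheorem}[Theorem \ref{thm:main}]\label{mainthm}
For all $\theta$ outside a countable set the following holds. For any square roots $K_{L_i}^{1/2}$ there are gradings and spin structures on the $L_i$, and quasi-isomorphisms of $A_\infty$-categories
\[\Fuk_\theta\;\simeq\;\DRH\otimes_\C\K\;\simeq\;\DQ\otimes_{\Cpp}\K\]
which take $L_i$ to $\sfM_i$. Every choice of spin structures occurs in this way.
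\end{maintheorem}

On morphism spaces this gives the isomorphism $HF^\bullet(L_i,L_j)\cong H^{\bullet-n}(\phi_{L_i\cap L_j})\otimes\K$ anticipated in \cite{BBDJS}. The substance of the theorem is that the triangle product and all higher products agree as well. In particular, $\Fuk_\theta$ is defined over $\C$ and can be computed from an arbitrarily small neighborhood of $\bigcup L_i$ without counting curves.

\subsection*{Formality}
Solomon and Verbitsky \cite{SV} showed that on a hyperk\"ahler manifold, for generic $\theta$, holomorphic Lagrangians bound no nonconstant polygons. They deduced that the Fukaya algebra of a single Lagrangian is formal, and recorded Smith's conjecture that the same holds for any cleanly intersecting collection (see also \cite[Conjecture 1.5.2]{Mla}). Mladenov \cite[Theorem 1.2.1]{Mla} proved that $\DQ$ is formal when the $L_i$ are K\"ahler and intersect cleanly in pairs. Formality survives field extensions and shifts of objects, so Theorem \ref{mainthm} has the following consequence.

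\begin{maincorollary}
If the $L_i$ are K\"ahler and intersect cleanly in pairs, then $\Fuk_\theta$ is formal for all $\theta$ outside a countable set and for all gradings and spin structures.
\end{maincorollary}

\subsection*{Microlocal sheaves}
Ganatra, Pardon and Shende \cite{GPS3} identify the wrapped Fukaya category of a stably polarized Weinstein manifold with a category of microsheaves. C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS1,CKNS2} identify perverse microsheaves with regular holonomic microdifferential modules. Combining the two, they embed an abelian category of deformation quantization modules in the homotopy category of the Fukaya category, in the Liouville setting with a $\C^\times$-action scaling $\Omega$. This is the earlier result closest to ours. Kuwagaki, Petr and Shende \cite{KPS} treat some nonexact situations by filling a prequantization bundle.

These results do not apply directly here. A compact $S$ is not exact. A neighborhood of the singular set $\bigcup L_i$ is exact, but has no evident Weinstein structure and need not be stably polarizable. Finally, the comparison in \cite{CKNS2} concerns abelian categories, and the one in \cite[\S8.3]{GS} concerns individual morphism complexes, whereas we need the products at chain level.

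\subsection*{Thickening with nearly acyclic fibres}
Our approach is to compare the categories one arity at a time, using a different cotangent bundle for each arity. Since $TS$ is quaternionic, the obstruction to a stable polarization has order at most two. It can therefore be killed on a fibre bundle whose fibre has no reduced rational cohomology below any prescribed degree $k$. We use such a bundle to thicken the $L_i$ to exact Lagrangians, conical at infinity, in the cotangent bundle of a closed manifold, where \cite{GPS3} applies. The thickening alters both Floer cohomology and microsheaf morphisms, but only in degrees comparable to $k$. A fixed number of $A_\infty$-operations cannot reach those degrees. Two algebraic limiting arguments then remove the bounds on area and on arity.

Embedding in high codimension is an idea of Shende and Nadler--Shende \cite{She,NS}, and our thickened Lagrangians are relatives of the doubles used in \cite{NS,GPS3}. Recovering a category from directed ones goes back to Abouzaid and Seidel; see \cite{GPS1}. The period argument of \S\ref{sect:floer} is that of \cite{SV}, and \S\ref{sect:efface} adapts an argument of Beilinson \cite{Bei}.

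\subsection*{What is not proved}
We do not treat modules with singular support, and we make no claim that holomorphic Lagrangians generate the Fukaya category. We obtain a bijection between spin structures and square roots, but do not identify it with the standard one, and we do not determine the gradings. We use Seidel's model of the Fukaya category \cite{Sei08,Sei15} and do not compare it with the de Rham model of \cite{SV}.

\subsection*{Conventions}
\begin{itemize}
\item $\K$ is the field of series $\sum c_jq^{e_j}$ with $c_j\in\C$ and $e_j\in\R$ tending to $+\infty$. It is algebraically closed. We embed $\Cpp$ in $\K$ by $\hbar\mapsto q$.
\item $A_\infty$-categories are cohomologically unital, and $\simeq$ denotes a quasi-isomorphism respecting the numbering of the objects. All $\Hom$'s are derived.
\item We write $G$ for the compact group $\mathrm{Sp}(n)$.
\item We use without further comment the basic analysis of classical Floer theory: transversality, gluing, orientations, the mean value inequality and the monotonicity lemma.
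\end{itemize}

\section{Directed categories}

In this section we prove two algebraic lemmas. An $A_\infty$-category with objects $1,\dots,m$ is \emph{directed} if $\hom(a,b)=0$ for $a>b$ and $\hom(a,a)$ is spanned by a strict unit.

\begin{lm}\label{lm:truncate}
Let $\cA\to\cC\leftarrow\cB$ be $A_\infty$-functors between directed categories with $m$ objects over a field, both equal to the identity on objects. Let $c\ge0$. Suppose that $\cA$ and $\cB$ have no cohomology above degree $c$, and that both functors are isomorphisms on cohomology in degrees $\le mc$. Then $\cA\simeq\cB$.
\end{lm}
\begin{proof}
Pass to minimal models. The linear term of $\cB\to\cC$ is injective, so after a formal diffeomorphism of $\cC$ this functor is the inclusion of a subcategory. The subcategory contains all morphisms of degree $\le mc$. Each component of $\cA\to\cC$ has nonpositive degree and fewer than $m$ inputs, so it takes values in $\cB$.
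\end{proof}

For a positive integer $a$ let $i(a)\in\{1,\dots,r\}$ be its residue modulo $r$. Given $\cA$ with objects $1,\dots,r$ and $m\le\infty$, let $\cA_m^\to$ be the directed category with $m$ objects and $\hom(a,b)=\cA(i(a),i(b))$ for $a<b$.

\begin{lm}\label{lm:reconstruct}
Let $\cA$ and $\cB$ be $A_\infty$-categories over $\K$ with objects $1,\dots,r$ and finite-dimensional cohomology, and suppose that $H^0\cB(i,i)=\K$. If $\cA^\to_m\simeq\cB^\to_m$ for infinitely many $m$, then $\cA\simeq\cB$.
\end{lm}
\begin{proof}
We may assume both are dg categories. Write $e$ for the copies of the units in $\hom(a,a+r)$, and let $\cA'_m$ be the localization of $\cA_m^\to$ at them. Morphisms in $\cA'_\infty$ are computed by $\colim_j\hom(a,b+jr)$, as in \cite[\S3]{GPS1}. Hence $\cA'_\infty=\colim_m\cA'_m$ is quasi-equivalent to $\cA$.

Let $H$ be a minimal model of $\cA$. Let $\cC_d$ be the free dg category on the composable words of length $\le d$ in $H$, with the cobar differential. Dg functors out of $\cC_d$ are $A_d$-functors out of $H$. Since $\cC_d$ has finitely many cells, the tautological functor $\cC_d\to\cA$ factors up to homotopy through $\cA'_m$ for large $m$ \cite[\S2]{TV}. Increasing $m$, we may assume that the factorization sends $x\in H(i,j)$ to $e^{-1}x$, with $x$ placed in $\hom(i,j+r)$, because this is true in the colimit. A quasi-isomorphism $\cA_m^\to\simeq\cB_m^\to$ sends each $e$ to a nonzero multiple of a unit, so it induces a functor $\cA'_m\to\cB$. The composite is an $A_d$-functor $H\to\cB$ which is bijective on cohomology.

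Thus the set $I_d$ of $A_d$-isomorphisms between the minimal models is nonempty for every $d$. It is a torsor for the algebraic group $\mathrm{Aut}_d$ of $A_d$-automorphisms of $H$. The images of $\mathrm{Aut}_{d'}$ in $\mathrm{Aut}_d$, for $d'\ge d$, are closed subgroups, so they stabilize. The images of $I_{d'}$ in $I_d$ then stabilize as well, and $\varprojlim I_d$ is nonempty.
\end{proof}

\section{Floer theory of holomorphic Lagrangians}\label{sect:floer}

In this section we reduce the study of $\Fuk_\theta$ to counts of small polygons near $L=\bigcup L_i$. The same submanifold may appear several times among the $L_i$.

\subsection{Periods}
By the contactification lemma (\cite[Proposition 2.5.3]{DK}, \cite[\S1.2]{GS}), a neighborhood $U$ of $L$ carries a principal $\C$-bundle $Y$ with a holomorphic contact form $\alpha$ such that $d\alpha=\Omega$. Moreover, there is a Legendrian $\Lambda=\bigcup\Lambda_i\subset Y$ which projects homeomorphically onto $L$. In a smooth trivialization we have $\alpha=dt+\lambda$, and $\Lambda_i$ is the graph of a function $g_i\colon L_i\to\C$, with
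\begin{equation}\label{eq:primitives}
d\lambda=\Omega,\qquad \lambda|_{L_i}+dg_i=0,\qquad g_i=g_j\ \text{ on } L_i\cap L_j.
\end{equation}
After shrinking $U$ we extend $\lambda$ to $S$. The closed form $\Omega-d\lambda$ vanishes on $U$. Let $\Gamma\subset\C$ be the countable group of its periods on $H_2(S,U;\Z)$, and call $\theta$ \emph{generic} if the ray $e^{i\theta}\R_{>0}$ misses $\Gamma$. We fix a generic $\theta$ and multiply $\Omega,\alpha,t,\lambda,g_i$ by $e^{-i\theta}$. From now on the real symplectic form is $\omega=\Re\Omega$, and $\Gamma\cap\R_{>0}=\emptyset$.

Reduce the structure group of $TS$ from $\mathrm{Sp}(2n,\C)$ to $G$. This gives an $\omega$-compatible almost complex structure $J$ such that $\Im\Omega$ vanishes on $J$-complex lines. It also trivializes the canonical bundle of $J$. The complex Lagrangian subspaces form one $G$-orbit, so each $L_i$ has constant phase and admits a grading. Fix gradings and spin structures.

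A \emph{pointed disc} is a disc with finitely many boundary punctures. We use metrics on pointed discs whose thin parts are flat strips of width one and whose thick parts vary in a compact family. When the number of punctures is at least two and is bounded, every point is within bounded distance of two different boundary components.

\begin{lm}\label{lm:constant}
Let $u$ be a $J$-holomorphic map of finite energy from a sphere or a pointed disc to $S$, taking each boundary component into some $L_i$. Then $u$ is constant.
\end{lm}
\begin{proof}
The integral $\int u^*\Omega$ is real and equals the energy. By the mean value inequality $du\to0$ along the ends, so each end approaches some $L_i\cap L_j$. Truncating the ends gives a cycle relative to $U$, and therefore $\int u^*(\Omega-d\lambda)\in\Gamma$. By Stokes' theorem and \eqref{eq:primitives}, $\int u^*d\lambda=0$. So the energy lies in $\Gamma$, and it must vanish.
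\end{proof}

In particular, there are no $J$-holomorphic discs or spheres. We define $\Fuk_\theta$ as in \cite{Sei08} and \cite[\S8]{Sei15}, using perturbation data whose almost complex structures equal $J$ along the boundary. Discs cannot bubble off, and sphere bubbling has codimension two because $c_1=0$.

\subsection{Small polygons}
Fix $m$. A \emph{perturbation} $\fp$ consists of the following data:
\begin{itemize}
\item Hamiltonian isotopies ending at diffeomorphisms $\varphi_1,\dots,\varphi_m$, such that the Lagrangians $L'_a=\varphi_a(L_{i(a)})$ are pairwise transverse and have no triple points;
\item a consistent regular family of domain-dependent almost complex structures for pointed discs with increasing boundary labels, equal to $\varphi_{a*}J$ on the boundary component labelled $a$.
\end{itemize}
We call $\fp$ \emph{small} if its Hamiltonians are $C^\infty$-small and its almost complex structures are $C^\infty$-close to $J$. Arbitrarily small perturbations exist. Counting polygons with boundary on the $L'_a$ defines a directed category $\Fuk_\fp$ over $\K$.

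The degree of an intersection point differs from the difference of the phase functions by a bounded amount. So there is a constant $c$, independent of $m$, such that for small $\fp$ all points of $L'_a\cap L'_b$ have degree in $[-c,c]$, for either order of $a$ and $b$.

Write $\Re\lambda|_{L'_a}+dg'_a=0$ with $g'_a$ close to $\Re g_{i(a)}$. The area of a polygon contained in $U$ is a signed sum of the values of $g'_a-g'_b$ at its corners. By \eqref{eq:primitives} these values tend to zero with $\fp$.

\begin{lm}\label{lm:small}
Let $\fp_\nu\to0$, and let $u_\nu$ be polygons for $\fp_\nu$ of bounded area. Then $du_\nu\to0$ uniformly with all derivatives, the images of the $u_\nu$ approach $L$, and their areas tend to zero.
\end{lm}
\begin{proof}
Suppose $du_\nu$ does not tend to zero uniformly. Center the domains at points where $|du_\nu|$ is maximal, and rescale if the maxima are unbounded. A subsequence converges to a nonconstant $J$-holomorphic plane, half-plane or pointed disc of finite energy with boundary on the $L_i$. This contradicts Lemma \ref{lm:constant}. Elliptic regularity handles the higher derivatives. Every point of the domain is within bounded distance of the boundary, so the images approach $L$. They then lie in $U$, and the areas tend to zero.
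\end{proof}

For small $\fp$, the polygons contained in $U$ are therefore exactly those of area at most $1$, and they stay near $L$. Counting them with signs and without weights defines a directed category $\cA_\fp$ over $\C$.

\begin{prop}\label{prop:limit}
Let $\cB$ be a directed category over $\C$, and suppose that $\cA_{\fp_\nu}\simeq\cB$ for a sequence $\fp_\nu\to0$. Then $(\Fuk_\theta)^\to_m\simeq\cB\otimes\K$.
\end{prop}
\begin{proof}
Rescale each generator of $\Fuk_{\fp_\nu}$ by a small power of $q$ so that polygons in $U$ have weight $1$. By Lemma \ref{lm:small}, the structure constants of $\Fuk_{\fp_\nu}$ and $\cA_{\fp_\nu}$ then differ by terms whose valuation tends to infinity.

The continuation construction gives an $A_\infty$-functor $\Phi_\nu\colon(\Fuk_\theta)_m^\to\to\Fuk_{\fp_\nu}$, a homotopy inverse $\Psi_\nu$ of its linear term, and the two homotopies. A curve contributes to these maps with exponent equal to its energy plus a curvature integral. The source and the number $m$ are fixed and the $\fp_\nu$ converge, so the interpolating data can be chosen with uniformly bounded curvature integrals. All matrix entries of these maps thus have valuation bounded below independently of $\nu$.

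Take $\cB$ minimal. Choose over $\C$ a quasi-isomorphism $p_\nu\colon\cA_{\fp_\nu}\to\cB$, a homotopy inverse $j_\nu$ of its linear term, and a homotopy. Consider the following finite system of polynomial equations over $\K$, in the entries of unknown maps $f,g,h$:
\[f\colon(\Fuk_\theta)^\to_m\to\cB\otimes\K\ \text{ is an $A_\infty$-functor},\quad dg=0,\quad f^1g=\id,\quad \id-gf^1=dh+hd.\]
The system does not depend on $\nu$. The maps $f=p_\nu\Phi_\nu$ and $g=\Psi_\nu j_\nu$, with the composite homotopy $h$, have entries of valuation bounded below. They satisfy the system up to errors whose valuation tends to infinity. If the system had no solution, the Nullstellensatz would write $1$ as a polynomial combination of the equations. Evaluating that identity on the approximate solutions gives a contradiction.
\end{proof}

\section{Microsheaves and DQ modules}

In this section we identify $\DRH$ and $\DQ$ with a dg category of microsheaves on the symplectization $\tilde Y=Y\times\C^\times$. We write $\tau$ for the coordinate on $\C^\times$, and give $\tilde Y$ the real Liouville form $\Re(\tau\alpha)$.

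\subsection{Microsheaves}
We use the following parts of the theory developed in \cite{NS,CKNS1}, over $\Z$ and over $\C$.
\begin{enumerate}
\item[(M1)] An exact symplectic manifold with a Maslov datum carries a sheaf of stable categories $\mush$, compatible with open embeddings. On a cotangent bundle, with the datum defined by the fibres, it receives a functor from sheaves on the base, and the Hom sheaves between their images are the $\muhom$ of \cite{KS90}. The obstructions to a homotopy between two Maslov data over $\Z$ lie in $H^1(-;\Z)$ and $H^2(-;\Z/2)$.
\item[(M2)] Let $p$ be a smooth fibre bundle over such a manifold. Near the zero section, give its relative cotangent bundle the sum of the Maslov datum of the base and the vertical polarization. Then the microsheaves supported on the zero section form the sheaf of categories $p^{-1}\mush$. For cotangent bundles this is \cite[Proposition 6.6.2]{KS90}. The general case is reduced to that one by the embedding and descent which define $\mush$ \cite[\S\S9--11]{NS}.
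\item[(M3)] The manifold $\tilde Y$ has a canonical Maslov datum, pulled back from $BG$. A spin structure on a smooth conic complex Lagrangian identifies the microsheaves supported on it with local systems \cite[Theorem 1.1, Corollary 1.2]{CKNS1}.
\end{enumerate}

We identify $L$ with $\Lambda\times\{1\}\subset\tilde Y$, and write $\mush(L)$ for the sections of $\mush$ along this subset. Let $\cS_i$ be the set of isomorphism classes of objects of $\mush(L)$ over $\Z$ which are supported on $\Lambda_i\times\C^\times$ and have microstalk $\Z$ in perverse degree zero. By (M3) it is a torsor for the finite group $H^1(L_i;\Z/2)$.

Let $\sfE_Y$ be the algebroid of microdifferential operators, and let $\RH$ be the sheaf of abelian categories of its regular holonomic modules. The objects $\sfM_i$ lie in $\RH(Y)$. One regards them as $\hW_S$-modules by passing to the formal completion $\hE_Y$ and restricting to the operators that commute with $\partial_t$. Here $\hbar^{-1}$ is a constant multiple of $\partial_t$. The category $\DRH$, with its monodromy forgotten, has morphism complexes
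\[\RG\bigl(L;\RHom_{\sfE^{\R,f}}(\sfM_i^{\R,f},\sfM_j^{\R,f})\bigr),\]
where $\sfE^{\R,f}$ is the algebroid of tempered microlocal operators on $\tilde Y$ \cite[\S8.2]{GS}. We need two further results.
\begin{enumerate}
\item[(R1)] There is a canonical anti-equivalence between perverse microsheaves and $\RH$, as sheaves of abelian categories on $Y$. On open subsets of projectivized cotangent bundles it is induced by the usual Riemann--Hilbert correspondence \cite[Theorem 1.1]{CKNS2}.
\item[(R2)] Under (R1), the Hom sheaves of $\mush$ are naturally isomorphic to the complexes $\RHom_{\sfE^{\R,f}}$. They have finite-dimensional stalks and are locally constant along $\C^\times$. Their direct images to $Y$ are the complexes $\RHom_{\sfE_Y}$, which are unchanged by formal completion \cite[\S\S8.1--8.3]{GS}.
\end{enumerate}

\begin{lm}\label{lm:integral}
Taking the microsheaf of $\sfM_i$ gives a bijection from square roots of $K_{L_i}$ to the complexifications of the elements of $\cS_i$.
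\end{lm}
\begin{proof}
Fix $\mu\in\cS_i$. Along $L$, the microsheaf of $\sfM_i$ is $\mu\otimes\ell$ for a complex local system $\ell$ of rank one. The construction is equivariant for $H^1(L_i;\Z/2)$, so it suffices to show that $\ell$ has monodromy $\pm1$ around every embedded real analytic loop.

Such a loop has a Stein neighborhood $L^\circ$ in $L_i$. The holomorphic tubular neighborhood theorem and Moser's argument identify $S$ with $T^*L^\circ$ near the loop. Uniqueness of contactifications then identifies $Y$ with an open subset of $P^*(L^\circ\times\C)$. In this chart $\sfM_i$ is the module of delta functions along $t=0$, up to a twist in the $\C^\times$-direction \cite[\S7.3]{GS}. Its microsheaf along $L$ comes from the constant sheaf on that hypersurface, which is defined over $\Z$.
\end{proof}

\subsection{Effacement}\label{sect:efface}
We will use the following remark several times. Let $R$ be a functor between abelian categories with an exact left adjoint $R'$, and let $R\cG\to P$ be a monomorphism. Push out $R'R\cG\to R'P$ along the counit. The result is a monomorphism $\cG\to\cG'$ such that $R\cG\to R\cG'$ factors through $P$.

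\begin{lm}\label{lm:beilinson}
Let $\cF$ and $\cG$ be germs of perverse sheaves at a point of a complex analytic space $Z$. Every germ of a morphism $\cF\to\cG[d]$ with $d>0$ is annihilated by some monomorphism of perverse germs $\cG\to\cG'$.
\end{lm}
\begin{proof}
For $d=1$ use the corresponding extension. For $d\ge2$ we argue by induction on $\dim Z$. There is nothing to prove in dimension zero.

First consider a bundle of punctured discs $p\colon B'\to B$ with a section $s$, and a local system $V$ on $B'$. The fibrewise cohomology of $V$ relative to $s$ is a local system $W$ concentrated in degree one. So $\id_W$ defines an extension $0\to V\to V'\to p^*W\to0$, whose connecting map is the surjection $W\to R^1p_*V$. The map $V\to V'$ kills $R^1p_*V$, and hence sends every cohomology class into the image of $H^\bullet(B;p_*V')$. Apply the remark to $p_*$ and use induction. We find that on a tower of such bundles every cohomology class of positive degree is killed by an embedding of local systems. The same then holds on finite covers of the tower.

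Choose a finite projection of $Z$ to a polydisc. By Weierstrass preparation, after shrinking $Z$, there is a function $f$ such that $Z_0=f^{-1}(0)$ has smaller dimension, $Z\setminus Z_0$ is a finite cover of a tower as above, and $\cF,\cG$ are lisse on $Z\setminus Z_0$. Let $i$ and $j$ be the inclusions of $Z_0$ and its complement. The functor $j_!$ is exact, as is tensoring with a local system. By the remark we may enlarge $\cG$ so that our class vanishes off $Z_0$. It then comes from a morphism $i^*\cF\to i^!\cG[d]$.

Consider the triangle $i^!\cG\to\phi_f\cG\to\psi_f\cG$, whose last two terms are perverse. The composite $i_*\psi_f\cG\to i_*i^!\cG[1]\to\cG[1]$ defines an extension $\cG\subset\cG'$ with $i^!\cG'=\phi_f\cG$. So we may assume that $i^!\cG$ is perverse. The complex $i^*\cF$ lies in perverse degrees $-1$ and $0$, and $d\ge2$. Two applications of the induction hypothesis give a monomorphism $i^!\cG\to P$ killing the class. Take $\cG'$ to be the pushout of $\cG$ and $i_*P$ under $i_*i^!\cG$.
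\end{proof}

\begin{lm}\label{lm:efface}
Let $\cF$ and $\cG$ be germs of perverse microsheaves at $y\in Y$. Every class of degree $d>0$ in $H^\bullet(\{y\}\times\C^\times;\muhom(\cF,\cG))$ is annihilated by a monomorphism $\cG\to\cG'$ of such germs.
\end{lm}
\begin{proof}
Again the case $d=1$ is clear. By \cite[Corollary 1.6.4, Theorem 5.1.1]{KK} and (R1), there is a chart $P^*Z$ in which $\cF$ and $\cG$ come from perverse sheaves in generic position; see also \cite{Was}. This means that over the image $x\in Z$ of $y$ their microsupports contain only multiples of $y$.

A generic curve through $x$ is then noncharacteristic. Writing $D'=\RHom(-,\C)$, it follows that $\cG_x$ lies in degrees $-\dim Z$ and $1-\dim Z$, while $(D'\cF)_x$ lies in degrees $\dim Z$ and $1+\dim Z$. So the first term of Sato's triangle
\[(D'\cF\otimes\cG)_x\to\RHom(\cF,\cG)_x\to\RG(\{y\}\times\C^\times;\muhom(\cF,\cG))\]
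lies in degrees $0,1,2$. A class of degree $d\ge2$ therefore lifts to the middle term. Now apply Lemma \ref{lm:beilinson} and the exactness of microlocalization on perverse sheaves.
\end{proof}

\subsection{Comparison of the dg categories}
Let $\cB$ be the full subcategory of $\mush(L)^{\op}$ over $\C$ spanned by the microsheaves of the $\sfM_i$.

\begin{thm}\label{thm:DQ}
We have $\cB\simeq\DRH$ and $\cB\otimes_\C\K\simeq\DQ\otimes_{\Cpp}\K$.
\end{thm}
\begin{proof}
We construct one dg category which maps to all three.

\textbf{Step 1}. Let $\cV$ be the tensor category of finite rank local systems on $\C^\times$. Let $\cN$ be the ring generated by $\log\hbar$ and the complex powers of $\hbar$. For $V\in\cV$ put $D(V)=(V\otimes\cN)^\Z$. This is the corresponding $\C[\hbar^{\pm1}]$-module with regular connection.

The category $\cV$ acts on $\sfE_Y$-modules by $V\otimes\sfM=D(V)\otimes_{\C[\hbar^{\pm1}]}\sfM$. Concretely, one conjugates the action by $\hbar^A$, where $2\pi iA$ is a logarithm of the monodromy. In particular, $\hW_S$ acts on the second factor and $t$ acts by the Leibniz rule. The elements of $\cN$ are local sections of $\sfE^{\R,f}$, so $(V\otimes\sfM)^{\R,f}=V\otimes\sfM^{\R,f}$. Tensoring with a local system is defined in any sheaf of linear categories on $\tilde Y$. Hence the degree zero part of (R2) shows that (R1) is $\cV$-linear, where $\cV$ acts on $\mush^{\op}$ through duals.

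For open $O\subset Y$, the universal property of the bounded derived category \cite[\S7.4]{BCKW} gives exact functors from $D^b(\RH(O))$ to $\mush(O\times\C^\times)^{\op}$ and to complexes of $\sfE_Y$-modules. They are $\cV$-linear and compatible with restriction. By Lemma \ref{lm:efface} and (R2), the stalks of the higher morphism groups in both targets are effaceable. An effaceable $\delta$-functor is universal, so both functors induce quasi-isomorphisms on the stalks of the morphism complexes.

\textbf{Step 2}. Let $\cR$ be the algebra of functions on $\Z=\pi_1(\C^\times)$ whose translates span a finite-dimensional space. It is a commutative algebra in $\mathrm{Ind}\,\cV$. The complexes
\[\cC_O(i,j)=\colim_{V\subset\cR}\Hom_{D^b(\RH(O))}(\sfM_i,V\otimes\sfM_j),\]
with composition given by the product of $\cR$, form a presheaf of dg categories with objects $1,\dots,r$. Let $\cC$ be the derived global sections of its sheafification along $\Lambda$.

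Restriction to $\tau=1$, followed by the evaluation $\cR\to\C$ at $0$, gives dg functors $\cC\to\cB$ and $\cC\to\DRH$. For a finite-dimensional representation $H$ of $\Z$ we have $H^1(\Z;\cR\otimes H)=0$, and evaluation identifies $H^0(\Z;\cR\otimes H)$ with $H$. By Step 1 and (R2), both functors are quasi-isomorphisms on stalks. They are therefore quasi-isomorphisms.

\textbf{Step 3}. We have $D(\cR)=\cN$. Put $\widehat\cN=\cN\otimes_{\C[\hbar^{\pm1}]}\Cpp$, and map it to $\K$ by $\hbar^z\mapsto q^{\Re z}$ and $\log\hbar\mapsto0$. Passing to the underlying $\hW_S$-modules and applying this homomorphism gives a dg functor $\cC\otimes\K\to\DQ\otimes\K$.

Again we check that it is a quasi-isomorphism on stalks. In a chart adapted to $L_i$, the module $\sfM_i$ has a Koszul resolution over $\hW_S$ on the operators $\partial_{x_1},\dots,\partial_{x_n}$. Over $\hE_Y$ it has one on these operators together with $t\partial_t$ plus a constant. So $\RHom_{\hE}(\sfM_i,V\otimes\sfM_j)$ is the fibre of the $\hbar$-connection on $D(V)\otimes\RHom_{\hW}(\sfM_i,\sfM_j)$. By \cite[Theorem A, \S5.1]{GS}, each stalk cohomology $H$ of $\RHom_{\hW}(\sfM_i,\sfM_j)$ is a finite-dimensional $\Cpp$-vector space with a regular connection. The connection on $\widehat\cN\otimes H$ is therefore surjective, and its kernel $H_0$ satisfies $H_0\otimes_\C\widehat\cN=\widehat\cN\otimes H$. Thus $H_0$ is the corresponding stalk cohomology for $\cC$, and $H_0\otimes_\C\K\to H\otimes_{\Cpp}\K$ is bijective.
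\end{proof}

\begin{cor}\label{cor:range}
For $\mu\in\cS_i$ and $\mu'\in\cS_j$, the complex $\Hom(\mu,\mu')$ over $\C$ has finite-dimensional cohomology concentrated in degrees $[0,2n]$. It vanishes if and only if $\Hom(\mu',\mu)$ does.
\end{cor}
\begin{proof}
By Lemma \ref{lm:integral} and Theorem \ref{thm:DQ} it suffices to check this in $\DQ$. The complexes $\RHom_{\hW}(\sfM_i,\sfM_j)[n]$ and $\RHom_{\hW}(\sfM_j,\sfM_i)[n]$ are Verdier dual perverse sheaves \cite[Theorem 7.2.3]{KS12}. Their support is compact of complex dimension at most $n$.
\end{proof}

\section{Thickening into a cotangent bundle}

In this section we fix an integer $k\ge3$ and thicken the $L_i$ to Lagrangians in a cotangent bundle.

\subsection{A nearly acyclic fibre}
Regard the standard representation $\HH^n$ of $G$ as a real symplectic vector space, with the form corresponding to $\omega$. Multiplication by the quaternion corresponding to the complex structure of $S$ commutes with $G$ and reverses this form. So $\HH^n$ is equivariantly isomorphic to its opposite.

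\begin{lm}\label{lm:fibre}
There is a closed manifold $F$ with a free $G$-action such that:
\begin{enumerate}
\item $F$ and $B=F/G$ are $2$-connected, and $H^j(F;\C)=0$ for $0<j<k$;
\item there is an equivariant Euclidean vector bundle $E\to F$ of rank at least $k$, with an equivariant isomorphism of symplectic bundles $E\otimes\C\cong\HH^n\oplus\C^l$ for some $l$.
\end{enumerate}
\end{lm}
\begin{proof}
The space $BG$ has a cell structure with cells only in dimensions divisible by four. Let $B_0$ be a finite skeleton of dimension greater than $k+2$. The obstruction to stably polarizing the tautological bundle is a map $o$ from $B_0$ to the infinite loop space $B(U/O)$. The sum of a symplectic bundle and its opposite is polarized, so $2o=0$. Hence $o$ lifts to the homotopy fibre of multiplication by $2$ on $B(U/O)$. That fibre has finite homotopy groups. Since $B_0$ is $3$-connected, $o$ lifts further to its $3$-connected cover.

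Let $B_1\to B_0$ be the homotopy fibre of the last lift. Then $B_1$ is $2$-connected and of finite type, the map $B_1\to B_0$ is a rational equivalence, and $o$ vanishes on $B_1$. Embed a finite $(k+2)$-skeleton of $B_1$ in a Euclidean space of large dimension, and let $B$ be the boundary of a regular neighborhood. Let $F\to B$ be the induced principal $G$-bundle. It is the homotopy fibre of $B\to BG$, so $\pi_jF$ is trivial for $j\le2$ and finite for $j<k$. This proves (1). The vanishing of $o$ on $B$ gives (2), after adding a trivial bundle to increase the rank.
\end{proof}

\subsection{The embedding}
Let $Q\to U$ be the $G$-bundle of frames, equipped with a connection, and put $P=Q\times_GF$. Consider the bundle
\[\pi\colon X=(Q\times_GT^*E)\times\C_t\times\C_\tau\longrightarrow U,\]
where $T^*E$ is the cotangent bundle of the total space of $E$. The connection extends the tautological form of $T^*E$ to a one-form $\beta_E$. For $\sigma\in[0,1]$ put
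\[\alpha_\sigma=dt+\Re\lambda+i\sigma\Im\lambda,\qquad\beta_\sigma=\beta_E+\Re(\tau\alpha_\sigma).\]
The fibre of $\pi$ is $T^*(E\times\C)$, and $\R_{>0}$ acts by scaling covectors. The horizontal spaces defined by the connection on $Q$ and by $\alpha_\sigma$ are $d\beta_\sigma$-orthogonal to the fibres. Along $R=P\times\C\times\R_{>0}\subset X$ the form $d\beta_\sigma$ restricts to $\tau\omega$ on them. So $d\beta_\sigma$ is symplectic near $R$.

Each end of the interval has its use. The form $\beta_0$ involves only $\Re\lambda$, so it is compatible with real perturbations of the $L_i$. For $\sigma=1$, the locus $\tau\ne0$ is the relative cotangent bundle of a bundle over $\tilde Y$ with fibre $E$.

\begin{lm}\label{lm:embedding}
After shrinking $U$, there are a conic neighborhood $X^\circ$ of $R\cap\{|t|\le1+\max|g_i|\}$, a closed spin manifold $N$, and a smooth family of homogeneous open embeddings $\iota_\sigma\colon X^\circ\to T^*N$ which pull back the tautological form to $\beta_\sigma$. The grading and the Maslov datum induced from $T^*N$ agree with those defined by the $G$-structure on $TU$ and the vertical polarization.
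\end{lm}
\begin{proof}
Let $X'=(Q\times_GT^*F)\times\C^2\subset X$. Its symplectic normal bundle is $E\otimes\C$. Put $N_0=P\times\C\times\R^l$. We also embed $X'$ in $T^*N_0$, as the covectors over $0\in\R^l$ which annihilate $\R^l$ and the horizontal spaces. The tautological form pulls back to $\beta_\sigma$.

Along $R$, the tangent space of $T^*N_0$ is the orthogonal sum of the vertical tangent space of $X'$, of $\C^l$, and of $TU\oplus T^*U$. On the last summand the form is the canonical one plus $\tau\omega$. The orthogonal complement of $TU$ in that summand is $(TU,-\tau\omega)$. So the normal bundle of the second embedding is associated with $\HH^n\oplus\C^l$, and Lemma \ref{lm:fibre} identifies the two normal bundles. The neighborhood theorem for contact submanifolds \cite[Theorem 2.5.15]{Gei}, applied with the parameter $\sigma$ to the quotients by $\R_{>0}$, gives the embeddings.

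The polarization of $TX|_R$ by the cotangent fibres of $N_0$ is determined by $G$-equivariant linear algebra over $F$. So the two gradings and the two Maslov data are pulled back from $B$, and they agree because $B$ is $2$-connected. The bundle $TN_0$ is also pulled back from $B$, so it is spin. Take $N$ to be the double of a sufficiently large compact domain in $N_0$.
\end{proof}

\subsection{Lagrangians in the fibre}
For $\tau$ near the positive axis write $\tau=\rho e^{i\vartheta}$ and $t=e^{-i\vartheta}(z+iy)$. Then $\Re(\tau\,dt)=\rho(dz+y\,d\vartheta)$. This identifies the relevant part of the fibre with an open subset of $T^*(E'\times\R_z)$, where $E'=E\oplus\R_\vartheta$ and $\rho>0$ is dual to $z$.

Fix a small $\epsilon>0$. Let $\chi(\rho)$ be $\epsilon^2$ times a fixed nondecreasing function, with $\chi(1)=0$, $\chi'(1)>0$, and $\chi=\epsilon^2$ for $\rho\ge2$. Let $b(v)$ be the function $\frac23(\epsilon^2-|v|^2)^{3/2}$ on $E'$, multiplied by a cutoff in $|v|/\epsilon$ which equals $1$ for $|v|\le\epsilon/2$ and is supported in $|v|<\epsilon$. The generating family
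\[\Phi(v,\rho,s)=\rho\bigl(\tfrac13s^3+s(|v|^2-\chi(\rho))+b(v)\bigr)\]
defines a $G$-invariant exact Lagrangian
\[D=\{(v,\,d_v\Phi,\,z=-\partial_\rho\Phi,\,\rho)\ :\ s^2+|v|^2=\chi(\rho)\}\]
with invariant primitive $\Phi+\rho z$. On it $z=\frac23s^3+\rho s\chi'-b$ is strictly increasing in $s$, and at $s=0$ either $v\neq0$ or $\chi'\ne0$. So $D$ is embedded. It has the following properties.
\begin{itemize}
\item It is a vector bundle over $F$ of rank $k'=\operatorname{rk}E+2\ge k+2$. The only critical locus of $\rho|_D$ is the Morse--Bott minimum $F_0=\{\rho=1\}\cong F$. Along $F_0$ we have $\tau=1$, and the covector in $T^*E$ vanishes.
\item It is conical for $\rho\ge2$. Its boundary at infinity $\Sigma$ is a bundle of $(k'-1)$-spheres over $F$.
\item Near the section $F_1=\{v=0,\ s=\epsilon\}$ of $\Sigma$, the cone on $\Sigma$ is the set on which $t$ and the covector in $T^*E$ vanish.
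\end{itemize}

For a $G$-invariant subset $D'$ of the fibre, let $L_i\ltimes_\sigma D'\subset X$ be the bundle over $L_i$ whose fibre is $D'$ translated in $t$ by $\Re g_i+i\sigma\Im g_i$. By \eqref{eq:primitives} and $G$-invariance, $L_i\ltimes_\sigma D$ is an exact Lagrangian for $\beta_\sigma$, with the same primitive as $D$. It lies in $X^\circ$ if $\epsilon$ is small. Define closed Legendrians
\[\Xi_i=\iota_1(L_i\ltimes_1\Sigma)\subset S^*N.\]

\begin{lm}\label{lm:cone}
\begin{enumerate}
\item For any compact family of positive contact flows defined near $\bigcup\Xi_i$, there is $\epsilon_0>0$ such that no chord from any $\Xi_i$ to any $\Xi_j$ has length in $(0,\epsilon_0]$.
\item If sheaves $\cG,\cG'$ on $N$ have microsupport at infinity in $\Xi_i,\Xi_j$, then $\muhom(\cG,\cG')|_{S^*N}$ is locally constant along the fibres of $\Xi_i\to L_i$.
\end{enumerate}
\end{lm}
\begin{proof}
First we show that the Whitney normal cone $C(\Lambda_j,\Lambda_i)$ lies in $\ker\alpha$. Near a point of intersection, $Y$ is a jet bundle in which $\Lambda_i=j^10$ and $\Lambda_j=j^1f$ for a holomorphic function $f$ \cite[\S1.4]{GS}. The claim then says that $|f|=o(|df|)$ at a critical point with critical value zero. This follows from the \L ojasiewicz inequality.

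Now take a vector in the normal cone between the cones on $\Xi_j$ and $\Xi_i$. In a local trivialization of $Q$, it is a limit of rescaled differences of points $(x'_\nu,\xi'_\nu+g_j(x'_\nu))$ and $(x_\nu,\xi_\nu+g_i(x_\nu))$, where $\xi_\nu,\xi'_\nu$ lie in the cone on $\Sigma$. Let $w$ be the limit of the rescaled $x'_\nu-x_\nu$. By the first paragraph, the rescaled $g_j(x'_\nu)-g_i(x_\nu)$ tend to $-\lambda(w)$. Since $\Sigma$ is $G$-invariant, our vector is the horizontal lift of $w$ plus a vector tangent to the cone on $\Sigma$. It is therefore symplectically orthogonal to the cone on $\Sigma$.

The Liouville field is tangent to that cone, so the tautological form vanishes on the normal cone. Chords of lengths tending to zero would produce a vector in the normal cone on which the form is positive. This proves (1). The microsupport of $\muhom$ lies in the normal cone \cite[Corollary 6.4.3]{KS90}, so it annihilates the tangent spaces of the fibres. Now (2) follows from \cite[Propositions 5.4.4, 5.4.5]{KS90}.
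\end{proof}

Choose a $G$-invariant Hamiltonian on the fibre which equals $\rho$ for large $\rho$, restricts on $D$ to a function of $\rho$ with positive derivative, and vanishes together with its differential along $F_0$. Its flow is positive at infinity. For small $s_1>\dots>s_m>0$ let $D_a$ be the image of $D$ at time $s_a$. Any two of the $D_a$ meet exactly along $F_0$. The intersection is clean, and their primitives agree there. Put
\[K_a^0=\iota_0(L_{i(a)}\ltimes_0D_a)\subset T^*N.\]
These Lagrangians are exact and conical at infinity, with disjoint boundaries. Their vertical tangent bundles are pulled back from the $2$-connected space $D/G$. With Lemma \ref{lm:embedding}, this shows that the grading and spin structure of $L_{i(a)}$ induce a grading and spin structure on $K^0_a$.

Let $T_s$ be the geodesic flow of some metric on $N$.

\begin{lm}\label{lm:link}
If the $s_a$ are small, the Legendrian link $\bigsqcup_a\partial K_a^0$ is isotopic to $\bigsqcup_aT_{s_a}\Xi_{i(a)}$.
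\end{lm}
\begin{proof}
For each $\sigma$ the Legendrians $\iota_\sigma(L_{i(a)}\ltimes_\sigma\partial D_a)$ are disjoint, because $g_i=g_j$ on $L_i\cap L_j$. At $\sigma=1$ they are the images of the $\Xi_{i(a)}$ under the flow of $|\tau|$ for the times $s_a$. Interpolate linearly between $|\tau|$ and the Hamiltonian of $T_s$. The components stay disjoint by Lemma \ref{lm:cone}(1).
\end{proof}

\section{Floer theory of the thickened Lagrangians}

In this section we embed $\cA_\fp$ in a directed Fukaya category of $T^*N$. We work with $\sigma=0$ and omit $\iota_0$. All choices of the previous section are made before $\fp$.

\subsection{Fibred perturbations}
Replace $L_{i(a)}$ and $\Re g_{i(a)}$ by $L'_a$ and $g'_a$ in the definition of $K_a^0$. The resulting exact Lagrangians need not be transverse in the fibre direction. Apply to each of them the time $\delta$ flow of the fibrewise Hamiltonian vector field of a generic compactly supported function. This gives pairwise transverse submanifolds $K_a$ fibred over the $L'_a$. We take $\delta$ small after $\fp$ has been chosen.

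A fibrewise Hamiltonian flow changes $\beta_0$ by an exact form plus a form vanishing on the fibres. So on $K_a$ the form $\beta_0$ is exact up to the restriction of a compactly supported section $\eta_a$ of $\pi^*T^*U$, of size $O(\delta)$. The $L'_a$ are transverse and have no triple points. We can therefore choose endomorphisms $p_a$ of $TU$ which are the identity on $TL'_a$ and zero on $TL'_b$ for $b\ne a$. Then every $K_a$ is an exact Lagrangian for
\[\beta=\beta_0-\sum_a\eta_a\circ p_a.\]
By Moser's argument, a small compactly supported diffeomorphism of $T^*N$ takes $\beta$ to the tautological form up to an exact term. We may thus regard the $K_a$ as small Hamiltonian perturbations of the $K_a^0$.

The pairwise intersections of the $K^0_a$ lie in the compact set $X_0=\bigcup_iL_i\ltimes_0F_0$. On a neighborhood $X^\flat$ of $X_0$, the horizontal lift of $J$ plus an invariant compatible structure on the fibre is tame. Extend it to a tame structure on $T^*N$ which is cylindrical at infinity. We use consistent domain-dependent families close to this one, chosen so that on $X^\flat$ the projection $\pi$ is holomorphic for the family in $\fp$.

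\begin{lm}\label{lm:confine}
As $\fp$ and $\delta$ tend to zero, all polygons with boundary on the $K_a$ approach $X_0$.
\end{lm}
\begin{proof}
Their corners approach the intersections of the $K^0_a$, where the primitives agree. So their areas tend to zero. A polygon leaving a given small neighborhood of $X_0$ crosses its boundary. A ball of fixed radius about the crossing point meets at most one $K_a$, and the almost complex structures are uniformly tame. The monotonicity lemma then bounds the area from below.
\end{proof}

Each polygon therefore projects to a polygon $u$ in $U$, and is a holomorphic section of $u^*X$. The projection can be constant only for a strip, since there are no triple points. The linearized operator is an extension of the operator of $u$ by a vertical operator, and nonconstant $u$ are regular. So regularity is achieved by a generic small choice of the fibrewise structures and of the off-diagonal terms, as in \cite[\S2]{Sei03}. Let $\cK$ be the resulting directed category over $\C$ with objects $K_1,\dots,K_m$.

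\subsection{Counting sections}
Let $a<b$. A generator of $\cK(a,b)$ is a pair $(x,y)$, where $x\in L'_a\cap L'_b$ and $y$ is an intersection point in the fibre over $x$. Its degree is $|x|+|y|$. The two Lagrangians in that fibre are small perturbations of $D_a$ and $D_b$. Their Floer complex $C_x$, formed in a small neighborhood $O$ of $F_0$, lies in degrees $[0,\dim F]$ and computes $H^\bullet(F)$ \cite{Poz}. Let $e_x\in C_x^0$ be the unique cocycle representing $1$. It represents the continuation element from $D_a$ to $D_b$.

In the opposite order, $y$ has degree $\dim D-|y|\ge k'$. Hence
\begin{equation}\label{eq:reverse}
HF^j(K_b,K_a)=0\qquad\text{for $a<b$ and $j<k'-c$.}
\end{equation}

Let $u$ be a nonconstant rigid polygon in $U$, with inputs $x_1,\dots,x_d$ and output $x_0$. Counting rigid sections of $u^*X$ defines a chain map $\Psi_u\colon C_{x_d}\otimes\dots\otimes C_{x_1}\to C_{x_0}$ of degree zero.

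\begin{lm}\label{lm:sections}
If $\fp$ and $\delta$ are small, then $\Psi_u(e_{x_d},\dots,e_{x_1})=e_{x_0}$.
\end{lm}
\begin{proof}
Trivialize $u^*X$ by parallel transport, first along a spine of the domain and then across it. By Lemma \ref{lm:small}, the area of $u$ is small and its derivatives are uniformly small. So the connection form is $C^\infty$-small and its curvature is $L^1$-small. Normalize the translation in $t$ at one boundary point. The boundary conditions are then $C^\infty$-close to the constant conditions $D_a$.

A section is now a map $w$ to the fibre which solves Floer's equation with the connection form as Hamiltonian term. There are further terms coming from $\delta$ and from the off-diagonal perturbation. They are chosen after $\fp$, and there are finitely many $u$, so we may take them arbitrarily small both pointwise and in $L^1$.

Scale all these terms, and the displacement of the boundary conditions, linearly to zero, keeping a small generic perturbation throughout. The curvature stays $L^1$-small. Indeed, on the thin parts the connection form has a single component, so its curvature scales linearly, and the thick parts have bounded area. The boundary conditions remain parallel up to the further terms, since the $D_a$ are $G$-invariant and translations scale linearly.

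At each stage of this homotopy, a solution $w$ with image in $\overline O$ therefore has small energy. By the mean value inequality its derivative is uniformly small. Every point of the domain is within bounded distance of two boundary components, so $w$ stays near $D_a\cap D_b=F_0$ and away from $\partial O$. The usual cobordism and gluing arguments thus apply inside $O$. They identify the map induced by $\Psi_u$ with the iterated Floer product on the groups $HF(D_a,D_b)$, or with the identity if $d=1$. A product of continuation elements is a continuation element. Since $C_{x_0}^{-1}=0$, the equality holds for cocycles.
\end{proof}

\begin{prop}\label{prop:fibred}
The assignment $x\mapsto e_x$ is a strict $A_\infty$-functor $\cA_\fp\to\cK$. It is an isomorphism on cohomology in degrees less than $k-c$.
\end{prop}
\begin{proof}
Consider a rigid polygon in $T^*N$ with inputs $(x_j,y_j)$, where all $|y_j|=0$. Its output $(x_0,y_0)$ satisfies
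\[|x_0|+|y_0|=\sum_{j=1}^d|x_j|+2-d.\]
If the projection $u$ is nonconstant, regularity gives $|x_0|\ge\sum|x_j|+2-d$. Since $|y_0|\ge0$, it follows that $|y_0|=0$ and that $u$ is rigid. The strips with constant projection give the differential of $C_x$, which kills $e_x$.

The spin structures are sums of horizontal and vertical ones, and the vertical generators involved have degree zero. So the sign of a polygon is the product of the signs of $u$ and of the section. By Lemma \ref{lm:sections},
\[\mu^d_\cK(e_{x_d},\dots,e_{x_1})=\sum_u\operatorname{sign}(u)\,\Psi_u(e_{x_d},\dots,e_{x_1})=\sum_u\operatorname{sign}(u)\,e_{x_0(u)}.\]
This proves the first statement. Filter $\cK(a,b)$ by $|x|$. The associated graded complex of $\cK(a,b)/\cA_\fp(a,b)$ has cohomology $\bigoplus_x\tilde H^{\bullet-|x|}(F;\C)$, which vanishes below degree $k-c$.
\end{proof}

\section{Comparison of the two categories}

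In this section we convert the thickened Lagrangians into sheaves on $N$, microlocalize them back to $\tilde Y$, and prove Theorem \ref{mainthm}.

\subsection{From Lagrangians to sheaves}
We use the following result of \cite{GPS3}; see Theorem 1.1 there and its proof.

\begin{thm}[Ganatra--Pardon--Shende]\label{thm:GPS}
Let $N$ be a real analytic manifold and $\Xi\subset S^*N$ a closed subanalytic isotropic subset. Then $\mathrm{Perf}\,\cW(T^*N,\Xi)^{\op}$ is equivalent to the category of compact objects in $\Sh_\Xi(N;\Z)$. Cotangent fibres and linking discs correspond to corepresentatives of stalks and microstalks. For $\Xi'\subset\Xi$, shrinking the stop corresponds to the left adjoint of the inclusion $\Sh_{\Xi'}\subset\Sh_\Xi$.
\end{thm}

Our $N$ is spin, so $\cW$ is defined using ordinary spin structures. Contact isotopies act on sheaves by \cite{GKS}, and we also write $T_s$ for the action of the geodesic flow. A compact smooth Legendrian can be made analytic by a contact isotopy, so the theorem applies to smooth links.

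The next lemma is a form of the Sato--Sabloff sequence of Kuo and Li \cite[\S4]{KL}. We include the argument because $\Xi_i\cup\Xi_j$ need not be subanalytic.

\begin{lm}\label{lm:sato}
Let $\cG,\cG'$ be bounded complexes on $N$ with microsupport at infinity in $\Xi_i,\Xi_j$. For all $s>0$ below a bound depending only on $\Xi_i$, $\Xi_j$ and the metric, the continuation map $\Hom(\cG,\cG')\to\Hom(\cG,T_s\cG')$ is an isomorphism, and there is an exact triangle
\[\Hom(\cG,T_{-s}\cG')\to\Hom(\cG,\cG')\to\RG(S^*N;\muhom(\cG,\cG')).\]
\end{lm}
\begin{proof}
Put $\cH=\RHom(p_1^{-1}\cG,p_2^!\cG')$ on $N\times N$, and let $\Delta_s$ be the open $s$-neighborhood of the diagonal $\Delta$. The kernels of $T_{-s}$ and $T_s$ are the constant sheaves on $\overline\Delta_s$ and $\Delta_s$, the latter shifted by $\dim N$. Thus
\[\Hom(\cG,T_s\cG')=\RG_{\overline\Delta_s}(\cH),\qquad\Hom(\cG,T_{-s}\cG')=\RG(\Delta_s;\cH)[-\dim N].\]
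By Lemma \ref{lm:cone}(1), $\partial\Delta_s$ is noncharacteristic for $\cH$ for small $s$. By the microlocal Morse lemma, both complexes are then independent of $s$. Letting $s\to0$ identifies them with $\RG_\Delta(\cH)=\Hom(\cG,\cG')$ and $\RG(\Delta;\cH)[-\dim N]$. The triangle is Sato's triangle for the microlocalization of $\cH$ along $\Delta$.
\end{proof}

From now on $m\ge2r$, and the $s_a$ are small enough for Lemmas \ref{lm:link} and \ref{lm:sato}.

\begin{prop}\label{prop:sheaves}
There are bounded complexes $\cG_1,\dots,\cG_r$ of $\Z$-modules on $N$, independent of $\fp$, such that $\cG_i$ has microsupport at infinity $\Xi_i$ and is simple along it. After tensoring with $\C$ they have the following properties.
\begin{enumerate}
\item For every small $\fp$, the category $\cK$ is quasi-isomorphic to the directed category with $\hom(a,b)=\Hom(\cG_{i(b)},\cG_{i(a)})$ for $a<b$.
\item The map $\Hom(\cG_j,\cG_i)\to\RG(S^*N;\muhom(\cG_j,\cG_i))$ is an isomorphism in degrees less than $k-c$.
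\end{enumerate}
\end{prop}
\begin{proof}
Take as stop a positive pushoff of $\bigsqcup\partial K^0_a$ by an amount much smaller than the differences of the $s_a$. For small $\fp$ and $\delta$, the objects $K_a$ and $K_a^0$ of $\cW$ are isomorphic. Pushing $K^0_a$ towards its own component of the stop is a cofinal wrapping \cite[\S2]{GPS2}. During this wrapping its boundary meets no other $\partial K^0_b$. Hence $HF(K_a,K_b)\to HW(K_a,K_b)$ is an isomorphism for $a\ne b$. Since $\cW$ is a localization of a directed category, and the $K_a$ may be included in the latter, there is a functor $\cK\to\cW\otimes\C$ inducing these maps for $a<b$.

The wrapped copies of $K_a^0$ meet a generic cotangent fibre in a bounded finite set. They meet a small linking disc of their own component once, and they miss those of the other components. So the sheaf corresponding to $K_a^0$ is constructible, and at infinity it is simple along that component and has no other microsupport. Transport these sheaves along the isotopy of Lemma \ref{lm:link}. We obtain sheaves $\cF_a$, simple along $T_{s_a}\Xi_{i(a)}$, with $HF(K_a,K_b)=H^\bullet\Hom(\cF_b,\cF_a)$.

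Put $\cG_i=T_{-s_i}\cF_i$ for $i\le r$. We claim that $\cF_a\cong T_{s_a}\cG_i$ when $i=i(a)$. Indeed, $K^0_a$ is isotopic to $K_i^0$ in the complement of the $i$th component of the stop. By the last statement of Theorem \ref{thm:GPS}, $\cF_i$ corepresents $\Hom(\cF_a,-)$ on sheaves with microsupport at infinity in $T_{s_i}\Xi_i$. By Lemma \ref{lm:sato}, so does $T_{s_i-s_a}\cF_a$, at least on bounded ones. Both objects are bounded and have that microsupport, so they are isomorphic.

Consider the directed category whose objects are the continuation maps $\cG_{i(a)}\to\cF_a$. Its morphism complex for $a<b$ is the homotopy fibre product of
\[\Hom(\cG_{i(b)},\cG_{i(a)})\to\Hom(\cG_{i(b)},\cF_a)\leftarrow\Hom(\cF_b,\cF_a).\]
Both arrows are isomorphisms by Lemma \ref{lm:sato}, since $s_a>s_b>0$. The two projections are therefore quasi-isomorphisms of directed categories. This proves (1).

For (2), choose $a<b$ with $i(a)=j$ and $i(b)=i$. Then $\Hom(\cG_j,T_{s_b-s_a}\cG_i)$ computes $HF(K_b,K_a)$. By \eqref{eq:reverse} it vanishes below degree $k+2-c$. Now apply the triangle of Lemma \ref{lm:sato}.
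\end{proof}

\subsection{Descent to the symplectization}

\begin{thm}\label{thm:local}
For every $m\ge2r$ there are $\mu_i\in\cS_i$ and integers $n_i$, with $|n_i|\le r(c+2n)$, having the following property. Let $\cB'$ be the full subcategory of $\mush(L)^{\op}$ over $\C$ on the objects $\mu_i[n_i]$. Then $\cA_\fp\simeq(\cB')^\to_m$ for all sufficiently small $\fp$. If $L_i=L_j$ and their spin structures are not isomorphic, then $\mu_i\ne\mu_j$.
\end{thm}
\begin{proof}
Make the preceding constructions with $k>m(c+4n)+c$.

\textbf{Step 1}. Let $P_L=\bigcup_i\iota_1(L_i\ltimes_1F_1)\subset S^*N$. It is a bundle $p\colon P_L\to L$ with fibre $F$. Near $P_L$, the embedding $\iota_1$ identifies $T^*N$ with a relative cotangent bundle over $\tilde Y$. By Lemma \ref{lm:embedding} the identification respects Maslov data. It takes the cone on $\Xi_i$ to the preimage of $\Lambda_i\times\C^\times$ in the zero section.

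By (M2) and (M3), the microlocalization of $\cG_i$ along $P_L$ is a shift of a rank one local system over $\Z$ on $p^{-1}(L_i)$. Since $F$ is simply connected, it is the pullback of $\mu_i[n_i]$ for some $\mu_i\in\cS_i$ and $n_i\in\Z$. Let $\cC$ be the full subcategory of $\mush(P_L)^{\op}$ over $\C$ on these pullbacks. Propositions \ref{prop:fibred} and \ref{prop:sheaves} give $A_\infty$-functors
\begin{equation}\label{eq:zigzag}
\cA_\fp\longrightarrow\cC^\to_m\longleftarrow(\cB')^\to_m.
\end{equation}
For $a<b$, write $i=i(a)$, $j=i(b)$ and $\cH=\muhom(\cG_j,\cG_i)$. On morphisms, \eqref{eq:zigzag} is the diagram
\begin{equation}\label{eq:chain}
\cA_\fp(a,b)\to\RG(S^*N;\cH)\to\RG(P_L;\cH)\leftarrow\cB'(i,j).
\end{equation}
By the same two propositions, its first arrow is an isomorphism in degrees less than $k-c$.

\textbf{Step 2}. Let $d_0$ be the lowest degree in which $\cB'(i,j)$ has cohomology, with $d_0=\infty$ if there is none. We show that the other two arrows of \eqref{eq:chain} are isomorphisms in degrees less than $d_0+k$.

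The sheaf $\cH|_{P_L}$ is the pullback of the Hom sheaf on $L$. The sheaves $R^ep_*\C$ are constant, because $G$ is connected, and they vanish for $0<e<k$. By the projection formula, the cone of the last arrow is an iterated extension of copies of $\cB'(i,j)[-e]$ with $e\ge k$.

For the middle arrow, note that $\cH$ is supported on $\Xi_j$. This is a sphere bundle over $p^{-1}(L_j)$, and $\cH$ is locally constant along its fibres by Lemma \ref{lm:cone}(2). The complement of the section $F_1$ is an oriented vector bundle of rank $k'-1$ over the antipodal section. Rotation in the $(\vartheta,s)$-plane is a fibrewise homotopy between the two sections. By the Thom isomorphism, the fibre of the middle arrow is $\RG(P_L;\cH)[1-k']$, which vanishes below degree $d_0+k+1$.

\textbf{Step 3}. If $d_0<-c$, then all arrows of \eqref{eq:chain} are isomorphisms in degree $d_0$. This is impossible, since $\cA_\fp(a,b)$ vanishes in that degree. So $d_0\ge-c$, and both functors in \eqref{eq:zigzag} are isomorphisms in degrees less than $k-c$.

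By Corollary \ref{cor:range}, $\cB'(i,j)$ lies in degrees $[n_j-n_i,\,n_j-n_i+2n]$. If it is nonzero, then so is $\cB'(j,i)$. Applying the bound $d_0\ge-c$ to both gives $|n_i-n_j|\le c+2n$. Hence $\cB'$ has no cohomology above degree $c+4n$. Lemma \ref{lm:truncate} now gives $\cA_\fp\simeq(\cB')_m^\to$.

Join $i$ and $j$ by an edge when $\cB'(i,j)\neq0$. Shifting all objects of one connected component by the same amount does not change $\cB'$ up to isomorphism. So we may arrange that $|n_i|\le r(c+2n)$.

Finally, suppose that $L_i=L_j$ with nonisomorphic spin structures. Then $L'_a$ and $L'_b$ are exact graphs in a Weinstein neighborhood of $L_i$. Up to a shift, $\cA_\fp(a,b)$ computes the cohomology of $L_i$ with coefficients in a nontrivial local system of rank one. That cohomology is concentrated in degrees $[1,2n-1]$. If $\mu_i=\mu_j$, the same complex would compute a shift of $H^\bullet(L_i;\C)$, which is nonzero in degrees $0$ and $2n$. So $\mu_i\ne\mu_j$.
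\end{proof}

\subsection{Proof of the main theorem}
Enlarge the collection so that each of the given submanifolds appears exactly once with each of its spin structures. Theorem \ref{mainthm} follows from the next statement by passing to full subcategories.

\begin{thm}\label{thm:main}
Let $\theta$ be generic. On each of the submanifolds there is a bijection between spin structures and square roots of the canonical bundle such that, for suitable gradings,
\[\Fuk_\theta\simeq\DRH\otimes_\C\K\simeq\DQ\otimes_{\Cpp}\K.\]
\end{thm}
\begin{proof}
The data $(\mu_i,n_i)$ of Theorem \ref{thm:local} range over a finite set which does not depend on $m$. So one choice, with category $\cB'$, occurs for infinitely many $m$. For these $m$, Proposition \ref{prop:limit} gives $(\Fuk_\theta)^\to_m\simeq(\cB'\otimes\K)^\to_m$. Since $H^0\cB'(i,i)=H^0(L_i;\C)=\C$, Lemma \ref{lm:reconstruct} gives $\Fuk_\theta\simeq\cB'\otimes\K$. Changing the gradings of the $L_i$ removes the shifts $n_i$.

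On each submanifold, the map from spin structures to $\cS_i$ is injective by Theorem \ref{thm:local}. Both sets are torsors for the same finite group, so the map is bijective. By Lemma \ref{lm:integral}, the $\mu_i$ are therefore the microsheaves of the modules $\sfM_i$, with each square root occurring once. Theorem \ref{thm:DQ} completes the proof.
\end{proof}

\end{document}
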